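\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ess}{\mathrm{ess}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Fourier-Mukai transforms of large volume stability conditions]{Fourier-Mukai transforms of large volume stability conditions on fibrations of relative dimension at most two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smooth complex projective variety has a distinguished component of Bridgeland stability conditions, containing its large volume limit. We show that a relative Fourier-Mukai transform given by a family of stable sheaves identifies the distinguished components of its source and target whenever the fibers have dimension at most two. The base may have any dimension, the fibers may have any singularities, and flatness is not required. This covers all the Bridgeland-Maciocia transforms of elliptic, K3 and abelian surface fibrations. We prove the same for threefold flops, and deduce that the large volume limits of all Fourier-Mukai partners of a threefold of Kodaira dimension at least two lie in one component.
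\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Fourier-Mukai transform $\Phi : D^b(Y) \to D^b(X)$ can be used to compare moduli spaces and counting invariants on $X$ and $Y$ only to the extent that we know what it does to stability. The main examples in higher dimensions come from fibrations: $X \to B$ is fibered in elliptic curves, K3 surfaces or abelian surfaces, and $Y$ is a moduli space of stable sheaves on the fibers \cite{BM}. In \cite{Lo}, Lo asked which kind of stability on $X$ is satisfied by the transform of a stable sheaf. For the product of an elliptic curve with a K3 surface of Picard rank one, he gave an answer up to codimension two, in terms of a limit of tilt stability.

Since then, Li \cite{Li} has constructed Bridgeland stability conditions on every smooth projective variety $X$. They lie in a single connected component $\Stab^\dagger(X)$ of the stability manifold \cite{LLL,Cheng}, and they recover Gieseker stability at large volume \cite{Xu}. The transform of a stable sheaf is therefore always stable for some point of $\Phi(\Stab^\dagger(Y))$. This only becomes useful if that point can be reached from the geometry of $X$ by wall-crossing, so Lo's question takes the following form:
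\begin{itemize}
\item[] Is $\Phi (\Stab^\dagger (Y))$ equal to $\Stab^\dagger (X)$?
\end{itemize}
Results in this direction are known for K3 surfaces \cite{Huy}, elliptic surfaces \cite{LM,Yos}, abelian threefolds \cite{MP,OPT}, and objects supported on a flopping curve \cite{To2}. On a fibration, the difficulty is that $\Phi$ turns large fibers into small ones, while Li's construction needs all volumes to be large.

In this article, we answer the question positively for fibrations of relative dimension at most two.

\subsection{Main results}

\begin{theorem}\label{main}
Let $X, Y$ be smooth complex projective varieties with morphisms to a projective variety $B$, and let $\Phi : D^b(Y) \to D^b(X)$ be a Fourier-Mukai equivalence. Suppose one of the following holds:
\begin{itemize}
\item[(A)] All fibers of $X \to B$ and $Y \to B$ have dimension at most $2$. The kernel of $\Phi$ is a sheaf on $X \times_B Y$, flat over $Y$, and the sheaves $\Phi(\OO_y)$ are Gieseker stable with respect to an ample divisor on $X$.
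\item[(B)] $X \to B \leftarrow Y$ is a flop of threefolds, and $\Phi$ is the equivalence of \cite{Br1}.
\end{itemize}
Then $\Phi (\Stab^\dagger (Y)) = \Stab^\dagger (X)$.
\end{theorem}

Part (A) applies to the transform in \cite{Lo}, to all the equivalences in \cite{BM}, and to their analogues over bases of higher dimension whenever these exist. Reducible and non-reduced fibers are allowed.

\begin{corollary}\label{cor1}
Let $\Phi$ be as in Theorem \ref{main}. Fix a polarisation of $Y$ and a numerical class $v$ on $Y$. Then there is $\sigma \in \Stab^\dagger (X)$ such that $\Phi E$ is $\sigma$-stable for every Gieseker stable sheaf $E$ of class $v$.
\end{corollary}

In particular this holds for slope stable torsion-free sheaves, with no modification in codimension two.

\begin{corollary}\label{cor2}
Let $X$ be a smooth projective threefold of Kodaira dimension at least $2$. For every Fourier-Mukai partner $Y$ of $X$, some equivalence takes $\Stab^\dagger(Y)$ to $\Stab^\dagger (X)$.
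\end{corollary}

\subsection{Idea of the proof}

We apply Li's covering trick to the base $B$. This replaces $X$ and $Y$ by varieties over a power $C^n$ of an elliptic curve. There, every stability condition can be deformed so that the volume of the base tends to infinity. Once the base is large, only objects that are \emph{nearly vertical} can obstruct a further deformation. These are objects whose restrictions to general divisors from the base are much smaller than the objects themselves.

A nearly vertical object need not be built from objects on fibers, so inequalities known on the fibers do not apply to it. The main work lies in proving two estimates for such objects directly (Lemma \ref{grid} and Proposition \ref{increase}). They imply that, over $C^n$, any stability condition for which points are stable can be deformed to large volume (Theorem \ref{geometric}). We then apply this on $Y$ to the transform of a large volume stability condition on $X$.

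For a base consisting of one point, Theorem \ref{geometric} reflects the known description of geometric stability conditions on surfaces \cite{Br3,Dell}. The use of $\mathrm{Pic}^0$ and the uniqueness argument in Section \ref{sec-base} follow \cite{FLZ,LMP}. The deformation of the base volume and its estimates are modelled on \cite{Liu,CF}.

\subsection{Relative dimension two vs higher relative dimension}

The bound on the fibers is used in Lemma \ref{grid} and in Section \ref{sec-geom}. We prove nothing about transforms with fibers of dimension three or more. Some restriction is to be expected in Theorem \ref{geometric}, as loci of geometric stability conditions can be disconnected \cite{OY}.

\subsection{Relations to other problems}

\subsubsection{Walls and counting invariants}

Every point of $\Stab^\dagger(X)$ has proper good moduli spaces of semistable objects \cite{HLR,LLL}, and the walls for a fixed class are locally finite. By Theorem \ref{main}, the moduli space of class $v$ at any large volume point of $Y$ and that of class $\Phi v$ at any large volume point of $X$ are separated by finitely many walls. This is the geometric input needed to compare Donaldson-Thomas invariants, as was done for abelian threefolds in \cite{OPT}.

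\subsubsection{Stability conditions in families}

One may ask whether every stability condition over $B$, in the sense of \cite{BLM}, comes from one on the total space. We do not settle this. Proposition \ref{essential} gives a sufficient condition, in any relative dimension, for a deformation on the fibers to lift.

\subsection{Outline of the paper}

Section \ref{sec-prelim} collects the results we quote. Section \ref{sec-base} treats varieties over $C^n$, and Section \ref{sec-nv} treats nearly vertical objects. In Section \ref{sec-geom} we connect geometric stability conditions to large volume. Theorem \ref{main} and its corollaries are proved in Section \ref{sec-proof}. The appendix contains two arguments about covers, adapted from \cite{Li}.

\section{Preliminaries}\label{sec-prelim}

We work over $\mathbb C$, and all functors are derived. Throughout, $V$ is a smooth connected projective variety of dimension $d \geq 1$, and $C$ is a fixed elliptic curve. The notation $a(F) \lesssim b(F)$ means that $a(F)$ is at most $b(F)$ times a constant independent of $F \in D^b(V)$. A \emph{functional} is a homomorphism $K_{\mathrm{num}}(V) \to \mathbb C$. It has the form $\int_V \gamma \cdot \ch(-)$ for a unique complex numerical cycle class $\gamma$, and we usually omit the integral sign.

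\subsection{Size and mass}

Fix a classical generator $\Gc$ of $D^b(V)$, and set
\[
  |F| = \sum_k \dim H^k (V, F \otimes \Gc).
\]
For fixed $K$ we have $\sum_k \dim H^k(F \otimes K) \lesssim |F|$. Hence $|F \otimes K| \lesssim |F|$, and $|W(F)| \lesssim |F|$ for every functional $W$.

Let $\sigma = (Z,\Pc)$ be a numerical stability condition \cite{Br2}. The mass of $F$ is $m_\sigma(F) = \sum |Z(F_j)|$, summed over the Harder-Narasimhan (HN) factors $F_j$. Mass is subadditive in triangles \cite{Ike}. Since $\Gc \boxtimes \Gc$ generates $D^b(V\times V)$, it follows that $m_\sigma (F) \lesssim |F|$.

We write $\Stab(V)$ for the set of $\sigma$ that also satisfy the \emph{mass-Hom bound} $|F| \lesssim m_\sigma(F)$ of \cite{HLR}. These have the support property on $K_{\mathrm{num}}(V)$, and form a union of components of the stability manifold. We call $\sigma$ \emph{rational} if $Z$ takes values in $\mathbb Q[i]$, and \emph{geometric} if all the $\OO_x$ are stable of the same phase. Set
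\[
  \|W\|_\sigma = \sup_{F \neq 0} |W(F)|/m_\sigma (F).
\]

\begin{lemma}\label{deform}
\begin{itemize}
\item[(a)] Let $\sigma_u$ be a smooth path such that $\Re (\dot Z_u(F)/Z_u(F)) \geq 0$ for all $\sigma_u$-semistable $F$. Then the mass of every object is nondecreasing in $u$.
\item[(b)] If $\kappa = \|W\|_\sigma < 1$, then the segment $Z + uW$, $0 \leq u \leq 1$, lifts to a path starting at $\sigma$. Along it, masses change by a factor between $1-\kappa$ and $(1-\kappa)^{-1}$.
\end{itemize}
\end{lemma}

We denote the endpoint in (b) by $\sigma + W$.

\begin{proof}
Let $F_j$ be the $\sigma_u$-HN factors of $F$. The $\sigma_{u'}$-phases of $F_j$ lie in an interval of length $O(|u-u'|)$, so
\[
  m_{\sigma_{u'}}(F) \leq \sum_j |Z_{u'}(F_j)| + O(|u-u'|^2).
\]
Taking $u' < u$ gives (a). In (b), the path exists by \cite[Theorem 1.2]{Bay}, applied to the quadratic form $|Z|^2 - |W|^2 - \epsilon \|\cdot\|^2$ for small $\epsilon$. Put $\kappa_u = \|W\|_{\sigma_u}$. The inequality above bounds the rate of change of $\log m_{\sigma_u}(F)$ by $\kappa_u$, and hence also that of $\log \kappa_u$. Thus $\kappa_u \leq \kappa/(1-u\kappa)$, and integrating gives the claim.
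\end{proof}

The next lemma is standard (cf.\ \cite{FLZ}).

\begin{lemma}\label{rigid}
Let $(Z,\Pc)$ and $(Z',\Pc')$ be stability conditions on a triangulated category. Then $\Pc(0,1] = \Pc'(0,1]$ in each of the following cases:
\begin{itemize}
\item[(a)] $Z = Z'$, $\Pc(0,1] \subset \Pc'(-1,2]$ and $\Pc'(0,1] \subset \Pc(-1,2]$;
\item[(b)] $\Im Z = \Im Z'$ and the slicings are at distance less than $1$.
\end{itemize}
\end{lemma}

\begin{proof}
Given $F \in \Pc(0,1]$, take the triangle $A \to F \to A'$ with $A \in \Pc'(1,2]$ and $A' \in \Pc'(\leq 1)$. Then $A \in \Pc(>0)$ and $A'[-1] \in \Pc(\leq 1)$, so $A \in \Pc(0,1]$. In case (a), the two constraints on $Z(A)$ force $A = 0$. In case (b), we have $A \in \Pc'(1,2)$, and the constraints on $\Im Z(A)$ force $A=0$. Hence $\Pc(\leq 1) \subset \Pc'(\leq 1)$, and we conclude by symmetry.
\end{proof}

\subsection{Large volume stability conditions}

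Let $\Gamma_n$ be the group of signed permutations, and $\pi_n : C^n \to C^n/\Gamma_n = \PP^n$ the quotient. Let $\Theta = \sum \Theta_j$, where $\Theta_j$ is the class of a fiber of the $j$-th projection. Then $\pi_n^*\OO(1)$ has class $2\Theta$. For $\Im z>0$, Liu's construction \cite{Liu,LMP,LLL} gives a geometric $\Gamma_n$-invariant stability condition on $C^n$ with central charge $-e^{-z\Theta}\ch$. We use the following results.
\begin{itemize}
\item[(F1)] Let $\iota : V \to \PP^N$ be an embedding and $\Im z \gg 0$. There is a geometric $\sigma_z \in \Stab(V)$ for which $F$ is semistable of phase $\phi$ exactly when $\pi_N^* \iota_* F$ is so for Liu's stability condition \cite{Li,LLL}. The component $\Stab^\dagger(V)$ containing it does not depend on $z$ or $\iota$ \cite{Cheng}.
\item[(F2)] For each numerical class $v$ there is such a $z$ for which all Gieseker stable sheaves of class $v$, with respect to $\iota^*\OO(1)$, are $\sigma_z$-stable with phase in $(0,1]$ \cite[Theorem 1.1]{Xu}.
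\item[(F3)] Numerical stability conditions are invariant under $\mathrm{Aut}^0(V)$ and $\mathrm{Pic}^0(V)$ \cite[Section 3.5]{Pol}. If $V$ is finite over an abelian variety, they are all geometric \cite{FLZ}.
\end{itemize}
If a finite group $\Gamma$ acts on $V$ and $\iota$ is equivariant, then $\sigma_z$ is $\Gamma$-invariant, by (F3) for $\PP^N$.

\subsection{Covers}

Let $f : V \to \PP^n$ be a morphism, nonconstant unless $n=0$. After composing $f$ with a general automorphism of $\PP^n$, the fiber product $V' = V \times_{\PP^n} C^n$ is smooth by Kleiman's transversality theorem, and connected by the Fulton-Hansen theorem. We call $\pi : V' \to V$ the \emph{cover defined by} $f$. The following lemma is proved in the appendix.

\begin{lemma}\label{descent}
There is a continuous map $\Stab(V')^{\Gamma_n} \to \Stab(V)$, called descent, such that $F$ is semistable of phase $\phi$ for the descent of $\sigma$ exactly when $\pi^*F$ is so for $\sigma$. The central charge is $Z \circ \pi^*/\deg \pi$.
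\end{lemma}

\section{Enlarging the base}\label{sec-base}

\textbf{Assumption.} In Sections \ref{sec-base}--\ref{sec-geom}, we fix a morphism $p = (p_1, \dots, p_n) : V \to C^n$. It is equivariant for a finite group $\Gamma$ that acts on $C^n$ through $\Gamma_n$. We write $\sigma \sim \sigma'$ if $\sigma$ and $\sigma'$ are joined by a path in $\Stab(V)^\Gamma$.

A lift of a path of invariant central charges is invariant if its starting point is. An object $F$ is \emph{vertical} if $p(\supp F)$ is finite, and $D_0$ denotes the category of vertical objects.

\subsection{Restriction to vertical objects}

Fix $j$, and write $F_c = F \otimes p_j^*\OO_c$ for $c \in C$.

\begin{lemma}\label{bayer}
Let $\sigma$ be a numerical stability condition, and $L$ a line bundle of nonnegative degree on $C$. Tensoring by $p_j^*L^{-1}$ preserves $\Pc(\leq \phi)$, and tensoring by $p_j^*L$ preserves $\Pc(>\phi)$. If $F \in \Pc(\phi)$, then $F_c \in \Pc[\phi,\phi+1]$.
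\end{lemma}

\begin{proof}
Let $A \in \Pc(>\phi)$ and $F \in \Pc(\leq \phi)$. As $P$ runs over $\mathrm{Pic}^0(C)$, the complexes $\mathrm{RHom}(A, F \otimes p_j^*P)$ are the derived fibers of a perfect complex $K$. They lie in degrees $\geq 1$ by (F3), so $H^0(K \otimes M) = 0$ for every line bundle $M$. This group is $\Hom(A, F \otimes p_j^*\widehat M)$, where $\widehat M$ is the Fourier-Mukai transform of $M$. If $\deg M = 1$, then $\widehat M$ is a line bundle of degree $-1$. Together with (F3), this proves the first claim, and the second follows by adjunction. The last follows from the triangles $F(-c) \to F \to F_c$ and $F \to F(c) \to F_c$.
\end{proof}

\begin{lemma}\label{unique}
Every numerical stability condition on $V$ restricts to $D_0$. It is determined by this restriction and its central charge.
\end{lemma}

\begin{proof}
Let $A \to F \to A'$ be the triangle in which $A$ is the first HN factor of $F$, of phase $\phi$. Then $A_c \in \Pc(\geq \phi)$ and $A'_c[-1] \in \Pc(<\phi)$. So if $A_c \neq 0$, the map $A_c \to F_c$ is nonzero. Two facts follow. First, if $F_c = 0$, then the same holds for all HN factors of $F$. Second, using also the dual argument for the last factor,
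\begin{equation}\label{sandwich}
  \phi^+(F) \leq \sup_c \phi^+(F_c), \qquad \phi^-(F) \geq \inf_c \phi^-(F_c) - 1.
\end{equation}

Let $D_j$ consist of the $F$ such that $p_k(\supp F)$ is finite for all $k > j$. By the first fact, every $\sigma$ restricts to each $D_j$. Suppose $\sigma$ and $\sigma'$ have the same central charge and agree on $D_{j-1}$. If $F \in D_j \cap \Pc(\phi)$, then $F_c \in \Pc'[\phi,\phi+1]$ for all $c$, so $F \in \Pc'[\phi-1,\phi+1]$ by \eqref{sandwich}. The same holds with the roles reversed. By Lemma \ref{rigid}(a) the two agree on $D_j$, and we conclude by induction.
\end{proof}

By Lemma \ref{rigid}, the restriction to $D_0$ is constant along any path on which $Z|_{D_0}$ is constant.

\subsection{Increasing the volume of the base}

For a functional $W$ and $t \geq 0$, set $W_t(F) = W(e^{-it\Theta} \cdot [F])$.

\begin{lemma}\label{ray}
For $\sigma \in \Stab(V)^\Gamma$, the path $Z_t$ lifts to a path $\sigma_t$, $t \geq 0$, which is constant on $D_0$. Write $m_t$ for its mass. For all $F$ and $j$, and $t \geq 4$:
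\begin{itemize}
\item[(a)] $m_t(F) \geq m_0(F)$;
\item[(b)] $m_t(F \otimes p_j^*L) \leq 2m_t(F)$ whenever $|\deg L| \leq t/4$;
\item[(c)] $m_t(F_c) \leq 24\, m_t(F)/t$ for some $c \in C$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider more generally $Z_{\mathbf t} = Z(e^{-i\sum t_j \Theta_j}\cdot -)$, and put $a_j(F) = Z_{\mathbf t}(F \otimes p_j^*\OO_c)$. Since $\Theta_j^2 = 0$, the functional $a_j$ does not depend on $t_j$, and $\partial Z_{\mathbf t}/\partial t_j = -ia_j$. By Lemma \ref{bayer}, $\Re(-ia_j/Z_{\mathbf t}) \geq 0$ on semistable objects.

So masses do not decrease along the lift of any path on which the $t_j$ increase, by Lemma \ref{deform}(a). The radius of the ball provided by the deformation theorem therefore does not shrink, and the whole path lifts. The endpoint depends only on $\mathbf t$, by Lemma \ref{unique}. This gives $\sigma_t$ and (a).

Now let $\mathbf t = (t,\dots,t)$. Comparing with the point where $t_j = 0$ gives $t|a_j(F)| \leq 2m_t(F)$. So $\sigma_t + (\deg L) a_j$ exists when $|\deg L| \leq t/4$. By Lemma \ref{unique}, it is the pullback of $\sigma_t$ under $- \otimes p_j^*L$, and (b) follows from Lemma \ref{deform}(b). For (c), take $k = \lfloor t/4 \rfloor$ distinct points $c_1, \dots, c_k$, and apply (b) to the triangle $F(-\sum c_l) \to F \to \bigoplus F_{c_l}$.
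\end{proof}

\subsection{The essential norm}

We measure the failure of $F$ to be vertical by
\[
  e(F) = \sum_j \min_{c \in C} |F \otimes p_j^*\OO_c|.
\]
Each minimum is attained for general $c$. Hence $e$ is subadditive in triangles, and $e(F) \lesssim |F|$.

Let $\|W\|^{\ess}_\sigma$ be the infimum of those $\kappa>0$ for which $|W(F)| - \kappa\, m_\sigma(F) \lesssim e(F)$. We call $W$ \emph{negligible} if this is zero. The condition does not depend on $\sigma$, and we write $Z \equiv Z'$ if $Z - Z'$ is negligible. Negligible functionals vanish on $D_0$. Functionals of the form $W(\Theta_j \cdot -)$ are negligible, so $Z_t \equiv Z$.

\begin{proposition}\label{essential}
Let $\sigma \in \Stab(V)^\Gamma$, and let $W$ be an invariant functional.
\begin{itemize}
\item[(a)] We have $\limsup_{t\to\infty} \|W\|_{\sigma_t} \leq \|W\|_\sigma^{\ess}$. So if $\|W\|_\sigma^{\ess}<1$, then $\sigma \sim \sigma_t + W$ for $t \gg 0$.
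\item[(b)] If $W$ is negligible and $t \gg 0$, then some $\sigma'' \sim \sigma$ agrees with $\sigma$ on $D_0$ and has central charge $(Z+W)_t$.
\item[(c)] If $\sigma' \in \Stab(V)^\Gamma$ agrees with $\sigma$ on $D_0$ and $Z' \equiv Z$, then $\sigma' \sim \sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{ray} we have $m_0 \leq m_t$ and $e(F) \lesssim m_t(F)/t$, uniformly in $t$. This gives (a). Expanding $e^{-it\Theta} = \prod (1-it\Theta_j)$ and using Lemma \ref{ray}(c) repeatedly gives $\|W_t\|_{\sigma_t} \leq 25^n \|W\|_{\sigma_t}$. So in (b) we can take $\sigma'' = \sigma_t + W_t$. For (c), take $W = Z'-Z$; then $\sigma'' = \sigma'_t$ by Lemma \ref{unique}.
\end{proof}

\section{Nearly vertical objects}\label{sec-nv}

A sequence $(F_\nu)$ of nonzero objects is \emph{nearly vertical} if $e(F_\nu)/|F_\nu| \to 0$. For example, take the structure sheaves of sections of growing height in a fibration over $C$. Directly from the definition, $\|W\|_\sigma^{\ess}$ is the supremum of $\limsup |W(F_\nu)|/m_\sigma(F_\nu)$ over such sequences.

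\subsection{Null sets}

Fix a nearly vertical sequence, and take limits in $\nu$ along a nonprincipal ultrafilter. For $K \in D^b(V)$ set
\[
  h^k(K) = \lim \frac{\dim H^k(F_\nu \otimes K)}{|F_\nu|}, \qquad h(K) = \lim \frac{\dim H^\bullet (F_\nu \otimes K)}{|F_\nu|}.
\]
Dimensions normalised in this way are familiar from \cite{ES}. By semicontinuity, $h^k$ and $h$ are constant on the very general members of an irreducible family of objects $K$.

We call $K$ \emph{null} if $h(K \otimes \Gc) = 0$, or equivalently if $h(K \otimes K') = 0$ for all $K'$. Null objects form a thick tensor ideal, so being null depends only on the support \cite{Tho}. We may thus speak of null closed subsets of $V$.

\begin{lemma}\label{atoms}
There is a countable set $S \subset C^n$ such that every closed subset of $V$ disjoint from $p^{-1}(S)$ is null.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the category of sequences of vector spaces of dimension $O(|F_\nu|)$, modulo the Serre subcategory of those with $\lim \dim/|F_\nu| = 0$. It has an additive dimension function that vanishes only on zero objects. In particular, injective endomorphisms in $\mathcal V$ are invertible. Let $\mathbf H \in \mathcal V$ be the sequence $H^\bullet(F_\nu \otimes \Gc)$.

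Choose very general $c_j \in C$, and let $T = \bigcup_j \{x_j = c_j\} \subset C^n$. Then $p^{-1}(T)$ is null, so twisting by $T$ does not change $\mathbf H$. Hence the coordinate ring $R = \bigcup_m H^0(\OO(mT))$ of the affine variety $C^n \setminus T$ acts on $\mathbf H$. If $f \in R$ acts injectively, then the preimage of $\{f=0\} \cup T$ is null.

For an ideal $I \subset R$, let $\mathbf H_I \subset \mathbf H$ be the common kernel of its elements. Consider the ideals $\mathfrak p$ that are maximal subject to $\mathbf H_{\mathfrak p} \neq 0$. Every $f \notin \mathfrak p$ acts injectively on $\mathbf H_{\mathfrak p}$, so $\mathfrak p$ is prime. The sum of the $\mathbf H_{\mathfrak p}$ is direct, because $\mathbf H_{\mathfrak p_0} \cap \sum_{l=1}^r \mathbf H_{\mathfrak p_l}$ is killed by $\mathfrak p_0 + \mathfrak p_1 \cdots \mathfrak p_r \supsetneq \mathfrak p_0$. As $\mathbf H$ has finite dimension, there are only countably many $\mathfrak p$. Let $S$ consist of one closed point from the zero set of each.

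Suppose $Q \subset V$ is closed and misses $p^{-1}(S)$. The ideal of $p(Q)$ in $R$ lies in no $\mathfrak p$, so a very general linear combination $f$ of its generators lies in no $\mathfrak p$. Then $f$ acts injectively, and $Q$ is null.
\end{proof}

We call a closed subset \emph{thin} if it meets each fiber over $S$ in a finite set. If $K$ has thin support, then twisting $K$ by a line bundle does not change $h^k(K)$ or $h(K)$. Indeed, a very general member of a very ample system meets $\supp K$ in a null set.

For a section $s$ of a line bundle $L$, let $[s]$ be the cone of $s : L^{-1} \to \OO$. There is a Mayer-Vietoris triangle $[ss'] \to [s] \oplus [s'] \to [s] \otimes [s']$. Suppose the objects $K \otimes [s_j] \otimes [s_l]$ have thin support for $j \neq l$. Then induction gives
\begin{equation}\label{MV}
  \Big| h(K \otimes [s_1 \cdots s_r]) - \sum_j h(K \otimes [s_j]) \Big| \leq \sum_{j<l} h(K \otimes [s_j] \otimes [s_l]).
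\end{equation}
If these objects are null, then $h^k(K \otimes [s_1 \cdots s_r]) = \sum_j h^k(K \otimes [s_j])$ for every $k$.

\subsection{Chern characters of nearly vertical objects}

The classes $c_k(E)$ of globally generated bundles span the rational cycle classes of codimension $k$. Indeed, such bundles generate $K_0(V)$, and the term linear in $a$ in $c_k(E^{\oplus a})$ is a nonzero multiple of $\ch_k(E)$.

\begin{lemma}\label{highcodim}
If the fibers of $p$ have dimension at most $\delta$ and $\gamma$ has codimension greater than $\delta$, then $\gamma \cdot \ch$ is negligible.
\end{lemma}

\begin{proof}
We may take $\gamma = c_k(E)$ as above. A very general degeneracy locus $Q$ representing $\gamma$ misses the fibers over $S$, so $\lim \chi(F_\nu \otimes \OO_Q)/|F_\nu| = 0$. The functional $\chi(- \otimes \OO_Q)$ is $\gamma \cdot \ch$ plus terms of higher codimension. Now use descending induction on $k$.
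\end{proof}

\begin{lemma}\label{grid}
Suppose the fibers of $p$ have dimension at most $2$. Let $H$ be ample and $M(k) = \max_{0 \leq j \leq k} h(\OO(-jH))$. For a class $\gamma$ of codimension $q \in \{1,2\}$ and $k \gg 0$,
\[
  \lim |\gamma \cdot \ch_{d-q}(F_\nu)|/|F_\nu| = O(M(k)/k^q).
\]
Also $h(\OO_D) = O(M(k)/k)$ for a very general member $D$ of a base point free linear system. The constants and the lower bound on $k$ do not depend on the sequence.
\end{lemma}

\begin{proof}
Let $E$ be globally generated of rank $r$, with determinant $L$. Choose $b$ so that $L' = L^{-1}(bH)$ is globally generated. Put $l = \lfloor k/2b \rfloor$ and $M = M(k)$.

Take sections $s_1, \dots, s_{2l}$, half of them determinants of $r$ very general sections of $E$, and half of them very general sections of $L'$. Their product $s$ is a section of $\OO(lbH)$. Take a second such collection $s'_j$, with product $s'$. Any two of these sections cut out a thin set, and any three a null set. Applying \eqref{MV} twice,
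\[
  \sum_{j,j'} h([s_j] \otimes [s'_{j'}]) = h([s] \otimes [s']) \leq 4M.
\]
Each type of pair occurs at least $l^2$ times on the left. So $h([s_j] \otimes [s_{j'}]) \leq 4M/l^2$ for $j \neq j'$. For $K = \OO$ or $\OO(-lbH)$, \eqref{MV} now gives $\sum_j h(K \otimes [s_j]) \leq 2M + 8M$. Thus the determinantal divisor $D$ of a very general map $\alpha : \OO^r \to E$ satisfies
\begin{equation}\label{divisorbound}
  h(\OO_D) \leq 10M/l, \qquad h(\OO_D(-lbH)) \leq 10M/l.
\end{equation}
With $r=1$, this is the second assertion.

Let $\widetilde D \subset V \times \PP^{r-1}$ be the smooth variety of pairs $(x,w)$ with $\alpha_x(w)=0$. The projection $g : \widetilde D \to D$ is an isomorphism where $\alpha$ has corank one. The locus of higher corank misses the fibers over $S$, so \eqref{divisorbound} also holds for $g_*\OO_{\widetilde D}$. The adjugate of $\alpha$ gives a map $E \to \OO_{\PP^{r-1}}(-1) \otimes L$ on $\widetilde D$, surjective on the corank one locus. Hence both $\OO_{\PP^{r-1}}(1)$ and $\OO_{\PP^{r-1}}(-1)(bH)$ are generated there by global sections on $\widetilde D$.

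Take very general sections $u_1, \dots, u_l$ of the first bundle and $u'_1, \dots, u'_l$ of the second. The fibers of $\widetilde D$ over $S$ have dimension at most one, so no two of these sections have a common zero on them. Pushing forward the Mayer-Vietoris triangles, we get
\[
  \sum_j h(g_*[u_j]) \leq h\big(g_*[u_1u_1' \cdots u_l u_l']\big) \leq 20M/l.
\]
So $h(g_*[u_j]) \leq 20M/l^2$ for some $j$. The Chern character of $g_*[u_j]$ is $c_2(E)$ plus terms of higher codimension. By Lemma \ref{highcodim}, this proves the case $q=2$. The case $q=1$ follows from it and \eqref{divisorbound}.
\end{proof}

\subsection{Deforming the real part}

\begin{proposition}\label{real}
Let $\sigma \in \Stab(V)^\Gamma$, and let $W$ be a real invariant functional. Suppose that $\limsup W(F_\nu)/|F_\nu| \leq 0$ for every nearly vertical sequence with $\phi^\pm(F_\nu) \to 1$. Then there is $\sigma' \sim \sigma$ with $Z' \equiv Z + W$ and $\Pc'(0,1] \cap D_0 = \Pc(0,1] \cap D_0$.
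\end{proposition}

\begin{proof}
Let $\mathcal H^k_\psi$ denote cohomology with respect to the heart $\Pc(\psi,\psi+1]$, and set
\[
  r_\psi(F) = \sum_k \Im \big(e^{-i\pi\psi} Z(\mathcal H^k_\psi F)\big) = \sum_j \big|\Im (e^{-i\pi\psi}Z(F_j))\big|,
\]
where the $F_j$ are the HN factors. Each $r_\psi$ is subadditive and at most $m_\sigma$, and $m_\sigma \lesssim r_{1/2} + r_{3/4}$. We first claim that
\begin{equation}\label{split}
  \sum_k e(\mathcal H^k_{1/2}F) \lesssim e(F) + r_0(F).
\end{equation}
By Lemma \ref{bayer}, the functor $F \mapsto F_c$ has amplitude $[-1,0]$ for each of these hearts. Its spectral sequence therefore degenerates, and
\[
  r_\psi(F_c) = \sum_k r_\psi\big((\mathcal H^k_\psi F)_c\big).
\]
The objects $\mathcal H^k_{1/2}F$ and $\mathcal H^k_{3/4}F$ differ by HN factors with phases in $(\frac12,\frac34] + \mathbb Z$, whose total mass is $\lesssim r_0(F)$. Adding the identities for $\psi = \frac12$ and $\psi = \frac34$, with $c$ general, gives \eqref{split}.

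Next we claim that
\begin{equation}\label{star}
  W(F) - \tfrac12 m_\sigma(F) \lesssim r_0(F) + e(F) \quad \text{for } F \in \Pc(\tfrac12,\tfrac32].
\end{equation}
Otherwise there is a sequence with $W(F_\nu) > \frac12 m_\sigma(F_\nu)$ on which $r_0$ and $e$ are $o(m_\sigma)$. After discarding HN factors of total mass $o(m_\sigma(F_\nu))$, its phases tend to $1$. This contradicts the hypothesis.

Let $b = \|W\|_\sigma$ and $W' = (W - b\,\Re Z)/(b+1)$. On $\Pc(\frac12,\frac32]$ we have $\Re Z = -r_{1/2}$ and $m_\sigma \leq r_{1/2} + r_0$. So on this heart $W' \geq -r_0$, while \eqref{star} bounds $W'$ from above. Summing over cohomology objects and using \eqref{split}, we find a constant $b'$ such that for all $F$
\[
  |W'(F)| \leq \kappa\, r_{1/2}(F) + b' r_0(F) + b' e(F), \qquad \kappa = \frac{b+1/2}{b+1} < 1.
\]
Now multiply $\Im Z$ by a large number $u$. By the Cauchy-Schwarz inequality, the essential norm of $W'$ becomes at most $\sqrt{\kappa^2 + (b'/u)^2} < 1$. Proposition \ref{essential}(a) gives a stability condition with central charge $\equiv (\Re Z + W)/(b+1) + iu \Im Z$. Rescaling the real and imaginary parts gives $\sigma'$. The heart on $D_0$ never changes, by Lemma \ref{rigid}(b).
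\end{proof}

To check the hypothesis of Proposition \ref{real}, we transfer vanishing statements from vertical objects to nearly vertical ones. The first step below is an analogue of the Serre vanishing theorem of \cite{AP}.

\begin{lemma}\label{vanishing}
Let $\sigma \in \Stab(V)$ be rational. Suppose $\Hom(K,A) = 0$ for all vertical $A \in \Pc(\leq a)$. Then $h^k(K^\vee) = 0$ for all $k \leq 0$, for every nearly vertical sequence with $\limsup \phi^+(F_\nu) < a$.
\end{lemma}

\begin{proof}
After decreasing $a$ slightly, we may assume that $\tan \pi a$ is rational. Then the heart $\Pc(a-1,a]$ is noetherian \cite[Proposition 5.0.1]{AP}. Let $L$ be the pullback of an exterior product of very ample line bundles on $C$. A very general divisor of $L$ is null, so twisting by $L$ does not change $h^k$. It thus suffices to show that $K \otimes L^N \in \Pc(>a)$ for $N \gg 0$.

We use induction on $\dim p(\supp K)$. If $K$ is vertical, so are its HN factors, and the claim is clear. Otherwise, choose a pencil $\langle s_0, s_1 \rangle$ of sections on $C^n$, no member of which vanishes on a positive-dimensional component of $p(\supp K)$. For $s \neq 0$ in the pencil, the cone of $s : K \to K \otimes L$ satisfies the hypothesis, because $A \otimes L \cong A$ for vertical $A$. So the claim holds for this cone.

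By Lemma \ref{bayer}, $\phi^-(K \otimes L^N)$ is nondecreasing. Suppose it never exceeds $a$. After lowering $a$ by an integer, it lies in $(a-1,a]$ for $N \gg 0$. Let $A_N \neq 0$ be the truncation of $K \otimes L^N$ to $\Pc(a-1,a]$. Each $s \neq 0$ induces maps $A_N \to A_{N+1}$. They are surjective for large $N$, and hence bijective for larger $N$ by noetherianity.

Identify the $A_N$ for large $N$ using $s_0$. Then $s_1$ becomes an endomorphism that does not depend on $N$. If $\lambda$ is an eigenvalue of it, then $s_1 - \lambda s_0$ is never bijective, a contradiction.
\end{proof}

We will also use duality. The functor $\DD F = F^\vee \otimes \omega_V[d]$ fixes each $\OO_x$ and preserves nearly vertical sequences. It takes $\sigma$ to the stability condition $\sigma^\vee$ with slicing $\DD \Pc(2-\phi)$ and central charge $\overline{Z} \circ \DD$.

\section{Geometric stability vs large volume}\label{sec-geom}

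\subsection{The large volume family}

\begin{lemma}\label{finite}
If $p$ is finite, then $\Stab(V)^\Gamma$ is nonempty and path connected. For $t \gg 0$, it contains a point with central charge $-e^{-it\Theta}\ch$ for which the $\OO_x$ have phase $1$.
\end{lemma}

\begin{proof}
It is nonempty by (F1), and all its points are geometric by (F3). Normalise them so that $\OO_x$ has phase $1$ and central charge $-1$. Then they all agree on $D_0$, and $Z \equiv -\ch_d$ by Lemma \ref{highcodim}. Now apply Proposition \ref{essential}(b) and (c).
\end{proof}

Return to an arbitrary $p$. Let $V \to \PP^N$ be a $\Gamma$-invariant finite morphism, with hyperplane class $H$. Every invariant rational ample class has a multiple of this form, since $V/\Gamma$ is projective. The resulting cover $\widetilde V$ is finite over $C^N$. By Lemmas \ref{finite} and \ref{descent}, $\Stab(\widetilde V)^{\Gamma \times \Gamma_N}$ descends into a single path component
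\[
  \Sigma(V) \subset \Stab(V)^\Gamma.
\]
This component does not depend on the morphism. Indeed, two covers in general position have a smooth fiber product over $V$. An invariant stability condition on it descends to both covers, and from either one to the same point of $\Stab(V)$. Any two covers are in general position with a common third.

\begin{lemma}\label{family}
For $a \gg 0$ there is a geometric $\tau^a \in \Sigma(V)$ with central charge $-e^{-iaH}\ch$ and points of phase $1$, such that
\begin{equation}\label{twists}
  |F(jH)| \lesssim m_{\tau^a}(F) \quad \text{for } |j| \leq a/8,
\end{equation}
with a constant independent of $a$ and $j$.
\end{lemma}

\begin{proof}
On $\widetilde V$, start at the point with central charge $-e^{-it_0\Theta}\ch$ given by Lemma \ref{finite}. Follow the path of Lemma \ref{ray} for time $2a - t_0$, where $a \geq t_0$, and descend. Then \eqref{twists} follows from Lemma \ref{ray}(a) and (b). Points of $\widetilde V$ are stable, so the subobjects and quotients of $\pi^*\OO_x$ in $\Pc(1)$ are zero-dimensional sheaves. Hence $\OO_x$ is stable.
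\end{proof}

\textbf{Assumption.} For the rest of this section, the fibers of $p$ have dimension at most $2$. We call $\sigma \in \Stab(V)$ \emph{fiberwise geometric} if every $\OO_x$ is stable of phase $1$ in $D_0$, with $Z(\OO_x) = -1$.

\begin{proposition}\label{reach}
Let $\beta$ be a real invariant divisor class, and $\gamma$ a complex invariant class of codimension $2$. For $s \gg 0$, there is a fiberwise geometric $\tau \in \Sigma(V)$ with central charge
\[
  \equiv -\ch_d + (\beta + iH)\ch_{d-1} + (\gamma + sH^2)\ch_{d-2}.
\]
\end{proposition}

\begin{proof}
Put $s = a^2/2$. By Lemma \ref{highcodim}, the central charge of $\tau^a$ is
\[
  \equiv -\ch_d + iaH\ch_{d-1} + sH^2\ch_{d-2}.
\]
Let $W = \beta\, \ch_{d-1} + (\Re \gamma + ia \Im \gamma)\ch_{d-2}$. Lemma \ref{grid} with $k = \lfloor a/8 \rfloor$, together with \eqref{twists}, gives $\|W\|^{\ess}_{\tau^a} = O(1/a)$. So for $a$ large and then $t$ large, $W$ has norm at most $\frac12$ at $\tau^a_t$. We obtain $\tau$ from $\tau^a_t + W$ by dividing the imaginary part by $a$.

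It remains to see that $\OO_x$ stays stable in $D_0$ along the path $\tau^a_t + uW$. If not, it is strictly semistable for some $u$. Each Jordan-H\"older factor $A \in D_0$ then has $m_{\tau^a}(A) \leq 2$. Apply Lemma \ref{grid} to the constant sequence $A \otimes \Gc$. With \eqref{twists}, it gives $|A \otimes \OO_D| = O(1/a)$ for a very general $D \in |H|$. For large $a$ this integer vanishes, so $A$ has finite support. The central charges of the factors are then negative integers with sum $-1$, a contradiction.
\end{proof}

\subsection{Fiberwise geometric stability conditions}

The next lemma adapts \cite[Lemma 10.1]{Br3} to possibly singular fibers.

\begin{lemma}\label{amplitude}
Let $\sigma$ be fiberwise geometric.
\begin{itemize}
\item[(a)] Every $F \in \Pc(0,1] \cap D_0$ has cohomology sheaves only in degrees $-1$ and $0$, and the sheaf in degree $-1$ is zero or pure of dimension $2$.
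\item[(b)] The restriction of $\sigma$ to $D_0$ is determined by $Z|_{D_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We may assume that $F$ is stable in $D_0$ and is not a point sheaf. Then $\Hom^{<0}(F,\OO_x) = 0 = \Hom^{\leq 0}(\OO_x,F)$ for all $x$. By Serre duality, $F$ is locally a complex of free modules in degrees $[1-d,0]$. Let $-k$ be the lowest degree in which $F$ has cohomology, and $\eta$ an associated point of that sheaf. The Auslander-Buchsbaum formula at $\eta$ gives $k \leq d - 1 - \mathrm{codim}\, \eta$. Since $\mathrm{codim}\,\eta \geq d-2$, the claim follows.

(b) By (a), vertical sheaves lie in $\Pc(-1,1]$. So Lemma \ref{rigid}(a) applies on $D_0$ to any two such stability conditions with the same central charge there.
\end{proof}

\begin{proposition}\label{increase}
Let $\sigma \in \Stab(V)^\Gamma$ be rational and fiberwise geometric, and let $H$ be an invariant ample class. For every $s \geq 0$, there is a fiberwise geometric $\sigma' \sim \sigma$ with $Z' \equiv Z + sH^2\ch_{d-2}$.
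\end{proposition}

\begin{proof}
Let $(F_\nu)$ be nearly vertical with $\phi^\pm(F_\nu) \to 1$. By Proposition \ref{real}, it is enough to show that
\begin{equation}\label{sign}
  \lim H^2\ch_{d-2}(F_\nu)/|F_\nu| \leq 0.
\end{equation}
Replace $H$ by a large multiple. Containing a given surface then imposes more than $n$ conditions on $|H|$. So we can fix $D \in |H|$ that meets every fiber in dimension at most one.

\smallskip

\emph{Step 1: $h^k(\OO_D(jH)) = 0$ for all $j$ and all $k \leq -2$.} Let $K = \OO_D((1-j)H)$, so that $K^\vee = \OO_D(jH)[-1]$. For vertical $A$, the complex $p_*R\mathcal Hom(K,A)$ has finite support. Therefore
\begin{equation}\label{nakayama}
  \Hom^{\leq 0}(K,A) = 0 \iff \Hom^{\leq 0}(K \otimes p^*\OO_b, A) = 0 \text{ for all } b \in C^n.
\end{equation}
By Lemma \ref{amplitude}(a) and the choice of $D$, the left side holds for all vertical $A \in \Pc(\leq 0)$. So $K \otimes p^*\OO_b \in \Pc(>0)$ for all $b$.

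These objects have bounded mass, so their HN factors have only finitely many classes. Hence they all lie in $\Pc(>a)$ for some $a>0$. By \eqref{nakayama} again, $\Hom(K,A) = 0$ for all vertical $A \in \Pc(\leq a)$. The claim now follows from Lemma \ref{vanishing}, applied to the sequence $F_\nu[-1]$, whose phases tend to $0$.

\smallskip

\emph{Step 2: restriction to codimension two.} Let $s_1, \dots, s_l$ be very general sections of $\OO(H)$, and put $N = \OO_D \otimes [s_1]$. Each $s_j$ cuts out a thin subset of $D$, and any two cut out a null subset. So the cone of $s_1 \cdots s_l : \OO_D \to \OO_D(lH)$ has $h^k$ equal to $l\,h^k(N)$. For $k \leq -2$, Step 1 gives
\[
  l\, h^k(N) \leq h^k(\OO_D(lH)) + h^{k+1}(\OO_D) = h^{k+1}(\OO_D).
\]
Letting $l \to \infty$, we obtain $h^k(N) = 0$ for $k \leq -2$.

\smallskip

\emph{Step 3: duality.} Apply Steps 1 and 2 to $\sigma^\vee$ and $\DD F_\nu$. The space $H^k(\DD F_\nu \otimes N)$ is dual to $H^{-k-2}(F_\nu \otimes N(2H))$, and $N$ has thin support. So $h^k(N) = 0$ for $k \geq 0$ as well.

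The phases of the $F_\nu$ are bounded, so $H^\bullet(F_\nu \otimes N)$ lies in a bounded range of degrees. Thus
\[
  \lim \chi(F_\nu \otimes N)/|F_\nu| = -h^{-1}(N) \leq 0.
\]
By Lemma \ref{highcodim}, this is \eqref{sign}.
\end{proof}

\begin{theorem}[Geometric stability vs large volume]\label{geometric}
Suppose the fibers of $p : V \to C^n$ have dimension at most $2$. Let $\sigma \in \Stab(V)^\Gamma$ be such that all the $\OO_x$ are stable in $D_0$, of the same phase. Then $\sigma \in \Sigma(V)$.
\end{theorem}

\begin{proof}
The condition on the $\OO_x$ is open \cite[Proposition 9.4]{Br3}. So we may assume that $\sigma$ is rational and fiberwise geometric. By Lemma \ref{highcodim},
\[
  Z \equiv -\ch_d + (\beta + iH)\ch_{d-1} + \gamma\, \ch_{d-2}
\]
for invariant classes $\beta$, $H$ and $\gamma$, with $H$ rational.

By Lemma \ref{amplitude}(a), the structure sheaf of a curve in a fiber lies in $\Pc(0,1]$. So $H$ is $p$-nef. By openness, the same holds for all divisor classes near $H$. Hence $H$ is $p$-ample, by Kleiman's criterion. Adding a multiple of $\Theta$ to $H$ changes the expression above by a negligible functional, so we may assume that $H$ is ample. After rescaling $\Im Z$, it is the hyperplane class of an invariant finite morphism.

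For $s \gg 0$, take $\tau \in \Sigma(V)$ from Proposition \ref{reach} and $\sigma' \sim \sigma$ from Proposition \ref{increase}. Their central charges differ by a negligible functional. They agree on $D_0$ by Lemma \ref{amplitude}(b), so $\sigma' \sim \tau$ by Proposition \ref{essential}(c).
\end{proof}

\section{Fourier-Mukai transforms and the distinguished component}\label{sec-proof}

Let $\Phi$ be as in Theorem \ref{main}. We may assume that $X$ and $Y$ surject onto $B$. Embed $B$ in $\PP^n$ in general position, with $n=0$ if $B$ is a point. Let $X' \to X$ and $Y' \to Y$ be the resulting covers, both denoted by $\pi$, and let $\Gamma = \Gamma_n$. The fibers of $X'$ and $Y'$ over $C^n$ are fibers of $X$ and $Y$ over $B$.

In both cases of the theorem, the kernel of $\Phi$ is a sheaf on $X \times_B Y$ (see \cite{Chen} for case (B)). Its pullback to $X' \times_{C^n} Y'$ defines a functor $\Phi' : D^b(Y') \to D^b(X')$ commuting with $\Gamma$. Flat base change gives
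\[
  \Phi'\pi^* \cong \pi^*\Phi, \qquad \pi_*\Phi' \cong \Phi\pi_*,
\]
compatibly with adjunction. So $\Phi'$ is bijective on $\Hom^\bullet(\pi^*F,F')$ for all $F$ and $F'$. Since $\pi^*$ takes generators to generators, $\Phi'$ is an equivalence. The following lemma is proved in the appendix.

\begin{lemma}\label{comparison}
$\Sigma(X')$ descends into $\Stab^\dagger(X)$, and $\Sigma(Y')$ descends into $\Stab^\dagger(Y)$.
\end{lemma}

\begin{lemma}\label{criterion}
Suppose there is $\sigma \in \Sigma(X')$ for which the objects $\Phi'(\OO_y)$, $y \in Y'$, are stable in $D_0$ of the same phase. Then $\Phi(\Stab^\dagger(Y)) = \Stab^\dagger(X)$.
\end{lemma}

\begin{proof}
The equivalence $\Phi'$ identifies the categories of vertical objects. So $\Phi'^{-1}\sigma \in \Sigma(Y')$ by Theorem \ref{geometric}. By Lemma \ref{comparison}, the descents of $\Phi'^{-1}\sigma$ and $\sigma$ lie in $\Stab^\dagger(Y)$ and $\Stab^\dagger(X)$. Since $\Phi'\pi^* \cong \pi^*\Phi$, the transform $\Phi$ takes the first to the second.
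\end{proof}

\subsection{Proof of Theorem \ref{main}(A)}

Let $H$ be the given ample divisor. For $y \in Y'$, the object $\Phi'(\OO_y)$ is a sheaf with direct image $\Phi(\OO_{\pi(y)})$. So it is Gieseker stable with respect to $\pi^*H$. These sheaves all have the same numerical class.

Embed $X'$ equivariantly by a multiple of $\pi^*H$. By (F2), they are all stable of the same phase for some $\sigma_z$. This $\sigma_z$ is invariant and geometric, so it lies in $\Sigma(X')$ by Theorem \ref{geometric}. Now apply Lemma \ref{criterion}. \qed

\subsection{Proof of Theorem \ref{main}(B)}

By general position, $\pi$ is \'etale along the finitely many exceptional fibers. Let $H$ be as in Lemma \ref{family} for $V = X'$, and put $\deg = H\ch_2$. Let $\Delta$ be the largest degree of a scheme-theoretic exceptional fiber.

A semistable vertical sheaf of slope $\chi/\deg < 1/\Delta$ has no sections. Indeed, we may assume it is stable, and hence a sheaf on a single fiber. The image of a nonzero section is then $\OO_Q$ for a curve $Q$ in this fiber. We have $H^1(\OO_Q) = 0$, because $B$ has rational singularities and the fibers have dimension at most one. So $\OO_Q$ has slope at least $1/\Delta$. In particular, no semistable vertical sheaf has slope in $(0,1/\Delta)$.

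Fix a rational $\epsilon \in (0,1/\Delta)$. By Proposition \ref{reach} and Lemma \ref{highcodim}, there is a fiberwise geometric $\sigma \in \Sigma(X')$ with
\[
  Z \equiv -\chi + (\epsilon + i)\deg.
\]
We may take it rational, by Proposition \ref{essential}(b). By Lemma \ref{amplitude}(a), it restricts to slope stability on $D_0$, with phase $\frac12$ corresponding to slope $\epsilon$.

We claim that no nearly vertical sequence has $\phi^\pm(F_\nu) \to \frac12$. For such a sequence, Lemma \ref{vanishing} with $K = \OO$ gives $h^k(\OO) = 0$ for $k \leq 0$. The same lemma for $\sigma^\vee$ and $\DD F_\nu[-1]$, where phase $\frac12$ corresponds to slope $-\epsilon$, gives $h^k(\OO) = 0$ for $k \geq 1$. So $\chi(F_\nu)$ and $\Re Z(F_\nu)$ are both $o(|F_\nu|)$. Then so are $\deg F_\nu$ and $Z(F_\nu)$, contradicting the mass-Hom bound.

After rotating phases by $\frac12$, the hypothesis of Proposition \ref{real} is therefore vacuous. We obtain $\sigma' \in \Sigma(X')$ with
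\[
  Z' \equiv -\chi + (\epsilon - i)\deg, \qquad \Pc'(\tfrac12,\tfrac32] \cap D_0 = \Pc(\tfrac12,\tfrac32] \cap D_0.
\]
This heart is generated by the semistable sheaves of slope in $(0,\infty]$ and the shifts $A[1]$ of the other semistable sheaves $A$. It contains the vertical objects of the perverse heart ${}^{-1}\mathrm{Per}$ of \cite{Br1}, which form a bounded heart on $D_0$. So the two coincide.

By \cite{Br1}, each $E = \Phi'(\OO_y)$ has the class of a point and is a quotient of $\OO$ in ${}^{-1}\mathrm{Per}$. Every nonzero quotient of $E$ thus has $\chi \geq 1$. So a nonzero proper subobject of $E$ has $\chi = 0$, and is of the form $A[1]$. It has $\Im Z' = \deg A > 0$, and hence phase less than $1$. Therefore $E$ is $\sigma'$-stable of phase $1$ in $D_0$, and Lemma \ref{criterion} applies. \qed

\subsection{Proofs of the corollaries}

For Corollary \ref{cor1}, take $\sigma_z \in \Stab^\dagger(Y)$ as in (F2), and set $\sigma = \Phi\sigma_z$.

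For Corollary \ref{cor2}, suppose first that $\kappa(X) = 3$. Then $Y$ is obtained from $X$ by a sequence of flops \cite{Kaw}. Suppose instead that $\kappa(X) = 2$. Toda \cite{To1} shows that $Y$ is then obtained either by flops, or by flops, followed by passage to a fine relative moduli space of stable sheaves on an elliptic fibration as in \cite{BM}, followed by more flops. Theorem \ref{main} applies to each step. \qed

\appendix

\section{Descent along covers}

\begin{proof}[Proof of Lemma \ref{descent}]
This is the argument of \cite{Li}, after base change. A point of $C^n \times_{\PP^n} C^n$ over $x \in C^n$ is given by choosing $y_1$ in the divisor $\sum_j ([x_j] + [-x_j])$, then $y_2$ in what remains after removing $[y_1] + [-y_1]$, and so on. Filter the structure sheaf of each of these divisors by its components, keeping $x_j$ and $-x_j$ adjacent. The twists that occur are by the negatives of the divisors $\{2x_j = 0\}$ and $\{x_j = x_k\} + \{x_j = -x_k\}$. The second of these is pulled back from the diagonal of $\PP^1 \times \PP^1$.

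So $\OO_{C^n \times_{\PP^n} C^n}$ is filtered by line bundles $L_g^{-1}$ on the graphs of the elements $g \in \Gamma_n$, where each $L_g$ is an exterior product of line bundles of nonnegative degree. All terms are flat over $\PP^n$, so the filtration pulls back to $V' \times_V V'$. By Lemma \ref{bayer} and the invariance of $\sigma$, the functor $\pi^*\pi_*$ preserves $\Pc(\leq \phi)$. Its left adjoint $\pi^*\pi_!$ therefore preserves $\Pc(>\phi)$.

By \cite[Theorem 2.1.7]{Pol}, for each $\phi$ there is a t-structure on $D^b(V)$ with aisle $\{F : \pi^*F \in \Pc(>\phi)\}$, for which $\pi^*$ is t-exact. Truncating $F$ at the HN phases of $\pi^*F$ gives its HN filtration. The mass-Hom bound holds because $|F| \lesssim |\pi^*F|$. Descent does not increase distances, so it is continuous.
\end{proof}

\begin{proof}[Proof of Lemma \ref{comparison}]
Take an embedding $X \subset \PP^N$ in general position, with cover $\widetilde X \subset C^N$. The variety $X' \times_X \widetilde X$ is a cover of both $X'$ and $\widetilde X$. An invariant stability condition on it descends both to $\Sigma(X')$ and to $\Stab(\widetilde X)^{\Gamma_N}$. The latter space is path connected by Lemma \ref{finite}. So it suffices to find one point in it that descends to $\Stab^\dagger(X)$.

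For $t \gg 0$, Lemmas \ref{finite} and \ref{unique} show that Liu's stability condition with $z = it$ lies in $\Stab(C^N)$, on a path as in Lemma \ref{ray}. We check, as in \cite{Li,CF}, that it restricts to $\widetilde X$.

Resolve $\OO_{\widetilde X}$ by $\OO$, followed by $N+1$ sums of line bundles $\pi_N^*\OO(-j)$, followed by a vector bundle. By the proof of Lemma \ref{ray}(b), twisting by these line bundles changes phases by $O(1/t)$. We also have $\Pc(0,1] \subset D^{[-N,0]}$ and $\Coh \subset \Pc[-N,1]$ \cite{Br3,FLZ}. So tensoring with a vector bundle lowers phases by at most $N+1$. Hence $- \otimes \OO_{\widetilde X}$ preserves each $\Pc(>\phi)$ for $t \gg 0$.

By \cite[Corollary 2.2.2]{Pol}, we obtain a $\Gamma_N$-invariant stability condition on $\widetilde X$, for which pushforward to $C^N$ preserves HN filtrations. It inherits the mass-Hom bound. By flat base change, its descent is the stability condition $\sigma_{it}$ of (F1), up to a positive scalar.
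\end{proof}

\begin{thebibliography}{99}
\bibitem{AP} D. Abramovich and A. Polishchuk, Sheaves of t-structures and valuative criteria for stable complexes, J. Reine Angew. Math. 590 (2006).
\bibitem{Bay} A. Bayer, A short proof of the deformation property of Bridgeland stability conditions, Math. Ann. 375 (2019).
\bibitem{BLM} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry and P. Stellari, Stability conditions in families, Publ. Math. IH\'ES 133 (2021).
\bibitem{Br1} T. Bridgeland, Flops and derived categories, Invent. Math. 147 (2002).
\bibitem{Br2} T. Bridgeland, Stability conditions on triangulated categories, Ann. of Math. 166 (2007).
\bibitem{Br3} T. Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141 (2008).
\bibitem{BM} T. Bridgeland and A. Maciocia, Fourier-Mukai transforms for K3 and elliptic fibrations, J. Algebraic Geom. 11 (2002).
\bibitem{Chen} J.-C. Chen, Flops and equivalences of derived categories for threefolds with only terminal Gorenstein singularities, J. Differential Geom. 61 (2002).
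\bibitem{Cheng} Y. Cheng, A remark on the full support property, arXiv:2608.14540.
\bibitem{CF} Y. Cheng and S. Feyzbakhsh, Stability conditions on threefolds, arXiv:2607.04788.
\bibitem{Dell} H. Dell, Stability conditions on free abelian quotients, arXiv:2307.00815.
\bibitem{ES} G. Elek and E. Szab\'o, Sofic groups and direct finiteness, J. Algebra 280 (2004).
\bibitem{FLZ} L. Fu, C. Li and X. Zhao, Stability manifolds of varieties with finite Albanese morphisms, Trans. Amer. Math. Soc. 375 (2022).
\bibitem{HLR} D. Halpern-Leistner and A.-A. Robotis, The space of augmented stability conditions, preprint, 2025.
\bibitem{Huy} D. Huybrechts, Derived and abelian equivalence of K3 surfaces, J. Algebraic Geom. 17 (2008).
\bibitem{Ike} A. Ikeda, Mass growth of objects and categorical entropy, Nagoya Math. J. 244 (2021).
\bibitem{Kaw} Y. Kawamata, D-equivalence and K-equivalence, J. Differential Geom. 61 (2002).
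\bibitem{Li} C. Li, A remark on stability conditions on smooth projective varieties, arXiv:2601.22994.
\bibitem{LLL} C. Li, Zh. Liu, Zi. Liu, E. Macr\`i, A. Perry, P. Stellari and X. Zhao, Stability conditions and moduli spaces on projective families, arXiv:2607.28411.
\bibitem{LMP} C. Li, E. Macr\`i, A. Perry, P. Stellari and X. Zhao, Stability conditions on products of curves and Hilbert schemes of surfaces, preprint, 2025.
\bibitem{Liu} Y. Liu, Stability conditions on product varieties, J. Reine Angew. Math. 770 (2021).
\bibitem{Lo} J. Lo, Fourier-Mukai transforms of slope stable torsion-free sheaves on a product elliptic threefold, arXiv preprint, 2017.
\bibitem{LM} J. Lo and C. Martinez, Geometric stability conditions under autoequivalences and applications: elliptic surfaces, J. Geom. Phys. (2023).
\bibitem{MP} A. Maciocia and D. Piyaratne, Fourier-Mukai transforms and Bridgeland stability conditions on abelian threefolds, Algebr. Geom. 2 (2015).
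\bibitem{OPT} G. Oberdieck, D. Piyaratne and Y. Toda, Donaldson-Thomas invariants of abelian threefolds and Bridgeland stability conditions, J. Algebraic Geom. 31 (2022).
\bibitem{OY} G. Ouchi and T. Yoshida, Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions, arXiv:2610.41344.
\bibitem{Pol} A. Polishchuk, Constant families of t-structures on derived categories of coherent sheaves, Mosc. Math. J. 7 (2007).
\bibitem{Tho} R. W. Thomason, The classification of triangulated subcategories, Compositio Math. 105 (1997).
\bibitem{To1} Y. Toda, F-M transforms and canonical divisors, Compositio Math. 142 (2006).
\bibitem{To2} Y. Toda, Stability conditions and crepant small resolutions, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{Xu} C. Xu, Bridgeland stability and Gieseker stability I: Limit stability, arXiv:2610.37032.
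\bibitem{Yos} K. Yoshioka, Stability and Fourier-Mukai transforms on an elliptic surface, arXiv:2604.26204.
\end{thebibliography}

\end{document}
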